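# Deciding the Common Fragment of CTL and LTL

Claude

*Autonomous unpublished manuscript*

**Abstract.** An LTL formula specifies a property of trees by requiring that every path satisfy it. It has been open since the 1980s whether one can decide if such a property is also expressible in CTL. Benerecetti, Della Monica, Matteo, Mogavero and Puppis recently decided the variant for PCTL, the extension of CTL with past operators, and left the case of CTL open.

We prove that expressibility of an LTL formula in CTL is decidable, and that it is EXPSPACE-complete. The proof rests on an effective characterisation of the regular ω-word languages $L$ for which "all paths belong to $L$" is definable in CTL. The characterisation is the same over binary trees and over trees of arbitrary branching. We also show that the problem for PCTL, previously known to lie between PSPACE and EXPSPACE, is PSPACE-complete.

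## 1 Introduction

LTL and CTL are the two standard specification languages of model checking, and neither subsumes the other [9]. To compare them, one associates with a word language $L$ the set $\triangle[L]$ of trees all of whose paths belong to $L$. Following [2], we write $F_1\mapsto F_2$ for the *membership problem* of deciding whether a specification in $F_1$ has an equivalent in $F_2$. An effective description of the common fragment LTL ∩ CTL calls for algorithms for both CTL ↦ LTL and LTL ↦ CTL.

The first problem was solved by Clarke and Draghicescu [5]. For the second, only partial results were known. Maidl [14] characterised the LTL properties expressible in the universal fragment ACTL. Bojańczyk [3] showed that LTL ↦ ACTL is decidable, and that some LTL properties are expressible in CTL but not in ACTL. Boker and Shaulian [4] gave necessary conditions and sufficient conditions for expressibility in CTL, which do not match.

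Other work concerns logics above CTL. Kupferman and Vardi [12], building on [11], proved that $\triangle[L]$ is definable in the alternation-free μ-calculus exactly when $L$ is recognised by a deterministic Büchi word automaton (DBW). The closest result to ours is that of Benerecetti et al. [2]. They show that, for LTL-definable $L$, the same criterion captures PCTL. Hence LTL ↦ PCTL is in EXPSPACE and is PSPACE-hard. They also reduce LTL ↦ CTL to PCTL ↦ CTL, whose decidability is unknown.

We solve LTL ↦ CTL directly. Our first result identifies what is needed beyond a DBW, in the form of two conditions, (C1) and (C2), defined in Section 3. Informally, they say that a rejected cycle cannot be traded for an accepted shortcut through its own vertices, as long as all mixtures of the two can still be accepted.

**Theorem 1.** *For a regular ω-word language $L$, the following are equivalent:*

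1. *$\triangle[L]$ is definable in CTL over all trees;*
2. *$\triangle[L]$ is definable in CTL over binary trees;*
3. *$L$ is LTL-definable, is recognised by a DBW, and satisfies (C1) and (C2).*

The conditions are decidable, and the resulting algorithm is optimal.

**Theorem 2.** *The membership problem LTL ↦ CTL is EXPSPACE-complete. Hardness already holds for formulae that define safety languages.*

**Corollary 3.** *Over binary trees, MSO ↦ LTL ∩ CTL is decidable.*

Finally, we close the complexity gap that [2] inherits from [12]. Allowing past operators in the target logic makes the problem strictly easier.

**Theorem 4.** *Deciding whether an LTL formula defines a DBW-recognisable language is PSPACE-complete. Hence so is LTL ↦ PCTL.*

Several ingredients have precedents. Condition (C1) resembles the Pin–Weil identity for level 3/2 of the concatenation hierarchy [15], the class behind Bojańczyk's result on ACTL. The necessity proof uses two families of indistinguishable trees, in the tradition of [9, 4]. The sufficiency proof uses a downward induction on the size of sets of states, reminiscent of the holonomy decomposition [7].

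## 2 Preliminaries

**Trees and walks.** Fix a finite alphabet $\Sigma$; for formulae, $\Sigma=2^{AP}$. Trees are unordered, $\Sigma$-labelled, finitely branching and without leaves. A tree is *binary* if every node has exactly two children. The *uniform tree* of $\gamma\in\Sigma^\omega$ is the binary tree in which every infinite path from the root spells $\gamma$.

Graphs are finite and directed, and their vertices are labelled by letters. The *word* of a finite walk $v_0\dots v_r$ in a graph, or of a finite path in a tree, is the sequence of labels of $v_0,\dots,v_{r-1}$. The last label is omitted so that words concatenate. We often use the same name for a walk and its word.

**CTL and colours.** CTL formulae are built from letters using Boolean connectives, $\mathsf{EX}\varphi$, $\mathsf E(\varphi\,\mathsf U\,\psi)$ and $\mathsf{EG}\varphi$. The *depth* of a formula is the nesting depth of the last three operators. The *$n$-colour* of a tree is its class under agreement on all formulae of depth at most $n$. The $n$-colour of a node is that of its subtree. There are finitely many $n$-colours, and each is defined by a formula of depth at most $n$. Induction on formulae gives the usual substitution property.

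- **(S)** If the subtree at a node $u$ is replaced by a tree of the same $n$-colour, then every node that is not a proper descendant of $u$ keeps its $n$-colour.

The *colour graph* $\mathcal C_n$ has the $n$-colours as vertices, each labelled by its root letter. It has an edge $x\to x'$ when some node of colour $x$, in some tree, has a child of colour $x'$. Applying (S) from the end of a walk backwards gives the following.

- **(R)** Every finite walk in $\mathcal C_n$ is the sequence of $n$-colours of a path in some tree.

**Word languages.** Let $L\subseteq\Sigma^\omega$ be regular. We denote by $Q$ the finite set of its *residuals* $s^{-1}L=\{\gamma : s\gamma\in L\}$, ordered by inclusion. Finite words act on $Q$ by $q\cdot w=w^{-1}q$, and we extend this notation to sets of residuals and sets of words.

The syntactic congruence [1] identifies $w$ and $w'$ if they are interchangeable, as regards membership in $L$, in all contexts $sw\gamma$ and $s(wv)^\omega$. It has finite index. A word $w$ is *idempotent* if it is congruent to $ww$. Every word has an idempotent power.

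We use two known facts.

- **(F1)** If an LTL formula $\varphi$ defines $L$ and $N=|\varphi|+2$, then membership in $L$ is unaffected by replacing factors $w^i$ by $w^j$ with $i,j\ge N$, even at infinitely many disjoint places [10]. In particular, $q\cdot w^N=q\cdot w^{N+1}$ for all $q$ and $w$.
- **(F2)** If $\triangle[L]$ is definable in CTL over binary trees, then $L$ is recognised by a DBW [11, 12]. For LTL-definable $L$, the language $\triangle[L]$ is definable in PCTL if and only if $L$ is recognised by a DBW [2, Section 5].

## 3 The two conditions

**Definition 5.** A *pattern* is a triple $(G,x,y)$, where $G$ is a graph, $x$ is a vertex, and $y$ is a non-empty closed walk at $x$ that visits every vertex and has an idempotent word. We write $\Lambda$ for the set of words of closed walks at $x$, including the empty word.

The language $L$ satisfies (C1), respectively (C2), if the corresponding implication holds for all patterns and all $z\in\Lambda$, $q\in Q$ and $\gamma\in\Sigma^\omega$:

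$$\Lambda\,zy\gamma\subseteq q\ \Longrightarrow\ y\gamma\in q, \tag{C1}$$

$$\Lambda\,(zy)^\omega\subseteq q\ \Longrightarrow\ y^\omega\in q. \tag{C2}$$

The graph of a pattern is strongly connected. Any non-empty closed walk through all vertices yields a pattern once it is raised to a suitable power.

**Example 6.** Let $G$ have vertices $a=\{p\}$ and $b=\emptyset$, with edges $a\to a$, $a\to b$ and $b\to a$. Take $x=a$, $z=a$, and let $y$ be an idempotent power of $ab$. With $\gamma=b^\omega$, this pattern shows that $\mathsf F(p\wedge\mathsf Xp)$ violates (C1). It also shows that $\mathsf{GF}(p\wedge\mathsf Xp)$ violates (C2).

The next two lemmas put the conditions in the form needed for constructing formulae.

**Lemma 7.** *Let $L$ be LTL-definable and satisfy (C1). Let $(G,x,y)$ be a pattern, let $U\subseteq Q$ satisfy $U\cdot\Lambda\subseteq U$, and let $p$ be a minimal element of $U\cdot y$. Then $p\cdot zy=p$ for all $z\in\Lambda$.*

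*Proof.* Let $N$ be as in (F1).

*Step 1: a single chord.* Let $u$ be a non-empty word that acts idempotently on $Q$. Let $\alpha$ be a prefix of $u$, let $\beta$ be a suffix of $u$, and put $\mu=u\alpha\beta u$. We claim that

$$q\cdot\mu^N\subseteq q\cdot u\qquad\text{for all }q\in Q. \tag{1}$$

Take a simple cycle spelling $u^4$. Add an edge from the last position of the prefix $u\alpha$ to the first position of the suffix $\beta u$. The closed walks at the first position spell the words of $\Lambda'=\{u^4,\mu\}^*$. An idempotent power $y'$ of $u^4$ makes this graph a pattern.

For every $\ell\in\Lambda'$, the word $\ell\mu^Ny'$ acts on $Q$ as $\mu^N$ does. So $\gamma\in q\cdot\mu^N$ implies $\Lambda'\mu^Ny'\gamma\subseteq q$. By (C1), $\gamma\in q\cdot y'=q\cdot u$, which proves (1).

*Step 2: an absorbing word.* Let $\Gamma$ be the semigroup of maps on $Q$ induced by the words of $y\Lambda y$, composed from left to right. Among the idempotents of $\Gamma$ that fix $p$, choose $f$ with an image of least size. There is such an idempotent, since $y$ fixes $p$. Let $u\in y\Lambda y$ induce $f$. We claim that $uzu$ induces $f$ for every $z\in\Lambda$.

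Let $v_0\dots v_r$ be a closed walk at $x$ with word $z=a_0\dots a_{r-1}$. If $v_i=x$, let $\beta_i$ be empty. Otherwise let $\beta_i$ be a suffix of $y$ starting at an occurrence of $v_i$. Put $z_i=a_0\dots a_{i-1}\beta_i\in\Lambda$, so that $z_0$ is empty and $z_r=z$. We prove by induction that $uz_iu$ induces $f$. This is clear for $i=0$.

Suppose that $u'=uz_iu$ induces $f$. Then $ua_0\dots a_i$ is a prefix of $u'$, because $\beta_iu$ starts with the label of $v_i$. Also $\beta_{i+1}$ is a suffix of $u'$, because $u'$ ends with $y$. Let $g\in\Gamma$ be the map induced by $uz_{i+1}u$, which is also induced by $u'uz_{i+1}u'$. Applying (1) to $u'$ gives $p\cdot g^N\subseteq p\cdot f=p$. Since $p\cdot g^N\in U\cdot y$, minimality gives $p\cdot g^N=p$.

The image of the idempotent $g^N$ is contained in that of $f$, so the two images are equal by the choice of $f$. Hence $g^N=fg^N=f$, and therefore $g=fg=g^{N+1}=g^N=f$. This proves the claim.

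*Step 3.* Let $z\in\Lambda$. For every $\ell\in\Lambda$, Step 2 gives

$$p\cdot\ell uzy=p\cdot u\ell uzy=p\cdot uzy=p\cdot zy.$$

Thus $\gamma\in p\cdot zy$ implies $\Lambda\,(uz)y\gamma\subseteq p$, and (C1) yields $\gamma\in p\cdot y=p$. So $p\cdot zy\subseteq p$, and minimality gives equality. ∎

**Lemma 8.** *Let $L$ be recognised by a DBW and satisfy (C2). Let $(G,x,y)$ be a pattern, and let $p\in Q$ satisfy $p\cdot zy=p$ for all $z\in\Lambda$. If some infinite walk from $x$ has its word in $p$, then $y^\omega\in p$.*

*Proof.* Take a complete DBW for $L$ in which all states are reachable. Let $D$ be the set of states whose language is $p$. Every word of $\Lambda y$ maps $D$ into $D$.

The infinite walk is accepted from every state of $D$. So it has a finite prefix along which all runs from $D$ visit an accepting state. Extend this prefix to a closed walk $\xi$ at $x$. Then every word of $\Lambda(y\xi y)^\omega$ is accepted from $D$. Now apply (C2) with $z=y\xi$. ∎

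## 4 The conditions are necessary

**Lemma 9.** *If $\triangle[L]$ is definable in CTL over binary trees, then $L$ is LTL-definable, is recognised by a DBW, and satisfies (C1) and (C2).*

*Proof.* On uniform trees the path quantifiers have no effect, so erasing them gives an LTL formula for $L$. Recognisability by a DBW is (F2).

Suppose that $(G,x,y)$, $z$ and $q=s^{-1}L$ witness a failure of (C1) or (C2). For every $n$, we construct two binary trees of the same $n$-colour, only one of which is in $\triangle[q]$. This suffices: placing them below a complete binary prefix spelling $s$ gives, by (S), two trees of the same $n$-colour that are separated by $\triangle[L]$.

**Rounds.** List the vertices of the walks $y$ and $zy$ as $y_1,\dots,y_r$ and $z_1,\dots,z_m$, omitting the final return to $x$. Since $y$ visits every vertex, we can choose indices $i_j$ with $z_j=y_{i_j}$, $i_1=1$ and $i_m=r$.

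Let $D$ be the acyclic graph on $\{1,\dots,m\}\times\{1,\dots,r\}$ in which $(j,i)$ has the label of $y_i$. Its edges lead from each vertex to its lexicographic successor, and from $(j,i_j)$ to $(j+1,i_{j+1})$. Every vertex except $(m,r)$ has one or two successors.

A *route* is a path from $(1,1)$ to $(m,r)$. The labels of a route, including the last one, spell a word of $\Lambda$. Two routes are distinguished:

- the route $Y$ visits every vertex of $D$ and spells $y^m$;
- the route $Z$ visits the vertices $(j,i_j)$ and spells $zy$.

Unfold $D$ from $(1,1)$ into a finite tree, duplicating the successor whenever there is only one. Each leaf corresponds to a route. A *round* is obtained by attaching two binary trees as the children of every leaf. We write $R(t;\,Z\mapsto t')$ for the round that attaches $t$ and $t'$ at the leaves corresponding to $Z$, and two copies of $t$ at all other leaves. We use the same notation for $Y$, and for both routes together.

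Consider all rounds whose attached trees have one fixed $n$-colour. By (S), the $n$-colour of a copy of a vertex of $D$ depends only on that vertex. So these rounds agree on letters and on all formulae $\mathsf{EX}\varphi$ of depth at most $n+1$. To compare their $(n+1)$-colours, it remains to consider formulae $\theta=\mathsf E(\varphi\,\mathsf U\,\psi)$ and $\theta=\mathsf{EG}\varphi$, with $\varphi,\psi$ of depth at most $n$.

Let $A$ be the set of routes along which $\varphi$ holds everywhere. Let $\kappa$ be true if $\theta$ is an until formula with a witness inside the unfolding of $D$, and false otherwise. Both $A$ and $\kappa$ are the same for all the rounds considered. Such a round satisfies $\theta$ if and only if $\kappa$ holds or some tree attached at a route of $A$ satisfies $\theta$. Moreover, since $Y$ visits all of $D$,

$$Y\in A\ \Longrightarrow\ Z\in A. \tag{2}$$

**Failure of (C1).** Suppose that $\Lambda zy\gamma\subseteq q$ and $y\gamma\notin q$. Let $g_0$ and $b_0$ be the uniform trees of $zy\gamma$ and $\gamma$, and put

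$$g_{i+1}=R(g_i;\,Z\mapsto b_i),\qquad b_{i+1}=R(g_i;\,Y\mapsto b_i).$$

Let $U=q\cdot\Lambda$. We have $U\cdot\Lambda\subseteq U$, and $y^m$ fixes every element of $U\cdot zy$. A simultaneous induction therefore shows that $g_i\in\triangle[p]$ for all $p\in U$, and $b_i\in\triangle[p]$ for all $p\in U\cdot zy$. In particular, $g_i\in\triangle[q]$. For $i\ge1$, the tree $b_i$ has a path spelling $y^{mi}\gamma$, so $b_i\notin\triangle[q]$.

We claim that all $g_i$ and $b_i$ with $i\ge 2n+1$ have the same $n$-colour. This is clear for $n=0$. Assume it for $n$, put $I=2n+1$, and let $G_i,B_i$ be the truth values of $\theta$ in $g_i,b_i$. If $\kappa$ holds or $A$ is empty, these values all agree for $i>I$. Otherwise, for $i\ge I$,

$$G_{i+1}=G_i\vee(Z\in A\wedge B_i),\qquad B_{i+1}=G_i\vee(Y\in A\wedge B_i).$$

If $Z\notin A$, then by (2) both values equal $G_I$ for $i\ge I+1$. If $Z\in A$, then both equal $G_I\vee B_I$ for $i\ge I+2$. The claim follows.

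**Failure of (C2).** Suppose that $\Lambda(zy)^\omega\subseteq q$ and $y^\omega\notin q$. Then $Y\ne Z$. Let $g_0$ be the uniform tree of $(zy)^\omega$. Define $g_{i+1}$ and $b_{i+1}$ as the unique solutions of

$$g_{i+1}=R(g_i;\,Z\mapsto g_{i+1}),\qquad b_{i+1}=R(g_i;\,Z\mapsto g_{i+1},\,Y\mapsto b_{i+1}).$$

Every infinite path from the root of $g_i$ spells a word of $\Lambda(zy)^\omega$, whereas $b_i$ has a path spelling $y^\omega$. So $g_i\in\triangle[q]$ and $b_i\notin\triangle[q]$.

We claim that all $g_i$ and $b_i$ with $i\ge n+1$ have the same $n$-colour. This is clear for $n=0$. Assume it for $n$, and let $i\ge n+1$. A witness for $\theta$ in $g_{i+1}$ or $b_{i+1}$ either enters a copy of $g_i$, or ends inside a copy of the unfolding of $D$, or follows the routes $Y$ and $Z$ forever. By (2), each of the two trees satisfies $\theta$ exactly when one of the following holds:

- $A\neq\emptyset$ and $g_i$ satisfies $\theta$;
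- $\kappa$ holds;
- $\theta$ is an $\mathsf{EG}$ formula and $Z\in A$.

The last two alternatives do not depend on $i$. So $\theta$ has the same truth value in all trees of index at least $n+2$, which proves the claim. ∎

## 5 The conditions are sufficient

Throughout this section, $L$ satisfies item 3 of Theorem 1, and trees have arbitrary finite branching. For a node $v$, define

$$M_n(v)=\{q\in Q : \text{some tree in }\triangle[q]\text{ has the same }n\text{-colour as }v\}.$$

These are the residuals that formulae of depth $n$ cannot rule out at $v$. The set $M_n(v)$ depends only on the $n$-colour of $v$ and is upward closed. Also $M_{n+1}(v)\subseteq M_n(v)$.

Let $q\in M_{n+1}(v)$. The following three properties hold.

- **(M1)** If $v$ has label $a$ and a child $v'$, then $q\cdot a\in M_n(v')$.
- **(M2)** For every path from $v$ to a node $u$, there is a walk $\zeta$ in $\mathcal C_n$ from the colour of $v$ to that of $u$, using only colours of the path, such that $q\cdot\zeta\in M_n(u)$.
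- **(M3)** For every infinite path from $v$, there is an infinite walk in $\mathcal C_n$ from the colour of $v$, using only colours of the path, whose word is in $q$.

To see this, take a tree in $\triangle[q]$ with the $(n+1)$-colour of $v$. Let $\chi_u$ define the $n$-colour of a node $u$, and let $\chi$ be the disjunction of the $n$-colours on the path. That tree satisfies $\mathsf{EX}\chi_{v'}$, $\mathsf E(\chi\,\mathsf U\,\chi_u)$ and $\mathsf{EG}\chi$, respectively. A witness in it gives the required child or walk.

Iterating (M1) loses one level of depth at each step. The central lemma says that the total loss along a path is bounded, whatever its length.

**Lemma 10.** *There is a constant $c$ such that $M_{k+c}(v)\cdot w\subseteq M_k(u)$ for every $k$ and every path from $v$ to $u$ with word $w$.*

*Proof.* For $m,h\ge0$, consider the following statement.

> $P(m,h)$: there is $c$ such that, for every $k$ and every path $v_0\dots v_r$ with word $w$, if $|Q\cdot w|\ge h$ and $|M_{k+c}(v_i)|\ge m$ for all $i$, then $M_{k+c}(v_0)\cdot w\subseteq M_k(v_r)$.

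If a constant works, then so does any larger one. The lemma is $P(0,0)$, and $P(m,h)$ is vacuous when $m>|Q|$ or $h>|Q|$. It therefore suffices to derive $P(m,h)$ from $P(m+1,0)$ and $P(m,h+1)$. Let $c$ work for both of these, and put $d=c+3$.

Choose $R$ so that every labelling of the pairs of an $R$-element set by elements of $Q^Q\times Q\times2^Q$ has a homogeneous subset of size four. We show that $Rd$ works for $P(m,h)$.

Suppose it fails for some $k$, and put $K=k+Rd$. Take a counterexample path $v_0\dots v_r$ of least length, with word $w$. There is $q_0\in M_K(v_0)$ whose successive images $q_1,\dots,q_r$ along $w$ satisfy $q_r\notin M_k(v_r)$. Subpaths inherit both hypotheses of $P(m,h)$. Minimality therefore gives $q_i\notin M_K(v_i)$ for all $i\ge1$.

*Step 1: checkpoints.* For $k\le n<K$, let $i(n)$ be the first position $i$ with $q_i\notin M_{n+1}(v_i)$. Then $i(n)\ge1$, and (M1) gives $q_{i(n)}\in M_n(v_{i(n)})$. So $q_i\in M_n(v_i)\setminus M_K(v_i)$ for $1\le i\le i(n)$, and consequently

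$$|M_n(v_i)|\ge m+1\qquad\text{for }1\le i\le i(n). \tag{3}$$

Also, $n>n'$ implies $i(n)<i(n')$.

Consider the $R$ levels $k,k+d,\dots,k+(R-1)d$. Label each pair $n>n'$ of them by three data:

- the map on $Q$ induced by the subpath from position $i(n)$ to position $i(n')$;
- the residual $q_{i(n)}$;
- the set $M_{n'}(v_{i(n)})$.

Let $n_1>n_2>n_3>n_4$ be homogeneous, with label $(e,p,U)$, and put $u_j=v_{i(n_j)}$. Then $e$ is idempotent, $p\cdot e=p$, and

$$U=M_{n_2}(u_1)=M_{n_3}(u_1)=M_{n_4}(u_3),\qquad p\in U,\qquad p\notin M_{n_3+1}(u_3). \tag{4}$$

Let $\sigma$ be the subpath from $u_1$ to $u_3$. Its word $w_0$ is non-empty and induces $e$.

*Step 2: a pattern.* Let $W$ be the set of $n_3$-colours of the nodes of $\sigma$ other than $u_3$. Let $x_1$ and $x_3$ be the $n_3$-colours of $u_1$ and $u_3$. A *crossing* is a walk of positive length in $\mathcal C_{n_3}$ from $x_1$ to $x_3$ whose vertices, except possibly the last, lie in $W$.

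By (R), every crossing $\zeta$ is realised by a path in a tree. By (3), $P(m+1,0)$ applies to that path at level $n_3$. Since $n_3-c\ge n_4$, equation (4) gives $U\cdot\zeta\subseteq U$. This holds in particular for $w_0$.

Form a graph from the subgraph of $\mathcal C_{n_3}$ induced by $W$ and a fresh simple path spelling $w_0$, with first vertex $x$. Add an edge from the last vertex of the fresh path to $x_1$. Add an edge to $x$ from every vertex of $W$ that has an edge to $x_3$ in $\mathcal C_{n_3}$.

The closed walks at $x$ spell exactly the products of words $w_0\zeta$, with $\zeta$ a crossing. The walk $w_0w_0$ visits every vertex, so a power $y$ of it makes this graph a pattern. We have $U\cdot\Lambda\subseteq U$, and $y$ induces $e$.

Choose a minimal element $p'$ of $U\cdot e$ with $p'\subseteq p$. Then $p'\in U$, and Lemma 7 gives

$$p'\cdot\zeta\cdot e=p'\qquad\text{for every crossing }\zeta. \tag{5}$$

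*Step 3: one until formula.* Let $s$ be the shortest non-empty suffix of $w_0$ such that $Q\cdot s=Q\cdot e$. Let $u$ be the node of $\sigma$ where $s$ starts, and write $s=as'$ with $a\in\Sigma$.

Since $p'\in M_{n_2}(u_1)$, property (M2) gives a walk $\zeta$ in $\mathcal C_{n_2-1}$ with $p'\cdot\zeta\in M_{n_2-1}(u)$. This walk uses only colours of nodes between $u_1$ and $u$. By (M1), $p'\cdot\zeta a$ belongs to $M_{n_2-2}$ at the next node of $\sigma$.

If $s'$ is empty, that node is $u_3$. Otherwise $Q\cdot s'\supsetneq Q\cdot e$, so

$$|Q\cdot s'|>|Q\cdot w_0|\ge|Q\cdot w|\ge h,$$

and $P(m,h+1)$ applies to the rest of $\sigma$. Since $n_2-2-c\ge n_3+1$, in both cases we obtain

$$p'\cdot\zeta s\in M_{n_3+1}(u_3).$$

Passing to $n_3$-colours shows that $\zeta s$ is the word of a crossing. The idempotent $e$ fixes every element of $Q\cdot s=Q\cdot e$. Hence (5) gives $p'\cdot\zeta s=p'$. So $p'\in M_{n_3+1}(u_3)$, and upward closure gives $p\in M_{n_3+1}(u_3)$. This contradicts (4). ∎

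We can now prove the characterisation.

*Proof of Theorem 1.* Item 1 trivially implies item 2, and item 2 implies item 3 by Lemma 9. Assume item 3. Let $c$ be as in Lemma 10, and put $d=c+1$ and $n=(|Q|+1)d$. We show that a tree with root $v_0$ is in $\triangle[L]$ if and only if $L\in M_{n+c}(v_0)$. This makes $\triangle[L]$ a union of $(n+c)$-colours, and hence definable in CTL.

The forward implication is immediate. For the converse, suppose that $L\in M_{n+c}(v_0)$, but some path $v_0v_1\dots$ spells a word outside $L$. Let $q_i$ be the residual reached at $v_i$. By Lemma 10, $q_i\in M_n(v_i)$ for all $i$.

Run a complete DBW for $L$ along this path. Since the run is rejecting, there are positions $i<i'$ such that:

- the automaton state and the $n$-colour are the same at $i$ and $i'$;
- no accepting state occurs from position $i$ onwards;
- every $n$-colour occurring from position $i$ onwards occurs between $i$ and $i'$.

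Let $y$ be an idempotent power of the word of $v_i\dots v_{i'}$, and put $p=q_i$. Then $p\cdot y=p$ and $y^\omega\notin p$.

The $|Q|+2$ sets $M_{jd}(v_i)$, for $0\le j\le|Q|+1$, form a decreasing chain. Two consecutive ones therefore coincide. So there is $k$ with $c\le k<n$ such that

$$M_{k-c}(v_i)=M_k(v_i)=M_{k+1}(v_i).$$

Call this set $U$. Let $G$ be the subgraph of $\mathcal C_k$ induced by the $k$-colours of $v_i,v_{i+1},\dots$, and let $x$ be the $k$-colour of $v_i$. Then $(G,x,y)$ is a pattern. By (R) and Lemma 10, $U\cdot\Lambda\subseteq U$.

We have $p\in U\cdot y$. Choose a minimal element $p'\subseteq p$ of $U\cdot y$. By Lemma 7, $p'\cdot zy=p'$ for all $z\in\Lambda$. Since $p'\in U=M_{k+1}(v_i)$, property (M3) gives an infinite walk in $G$ from $x$ whose word is in $p'$. Lemma 8 now yields $y^\omega\in p'\subseteq p$, a contradiction. ∎

## 6 The common fragment of CTL and LTL is decidable

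Patterns can be arbitrarily large. However, all of them map into a single graph built from an automaton for the complement of $L$.

**Lemma 11.** *Given a non-deterministic Büchi automaton $\mathcal N$ for $\Sigma^\omega\setminus L$, one can decide in polynomial space whether $L$ satisfies both (C1) and (C2).*

*Proof.* For a set $S$ of states, let $S\cdot w$ be the set reached on reading $w$. Let $\mathcal N(S)$ be the language accepted from $S$. The *profile* of a word records, for each pair of states, whether the word labels a run between them, and whether it labels such a run through an accepting state. Profiles form a monoid whose elements have polynomial size. Words with equal profiles are congruent.

Let $\mathcal G$ be the graph whose vertices are the pairs $(a,S)$, labelled by $a\in\Sigma$. It has an edge $(a,S)\to(a',S')$ whenever $S\cdot a\subseteq S'$. We claim that (C1) or (C2) fails if and only if there are a vertex $x=(a,S)$, a set $S_0\subseteq S$, and profiles $E=E^2$ and $F$ such that:

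1. $S_0$ is the set reached from the initial states by some word $s$.
2. There is a closed walk at $x$ with profile $F$, each of whose vertices (including $x$) lies on a non-empty closed walk at $x$ with profile $E$.
3. For words $y,z$ with profiles $E,F$, either $\mathcal N(S_0\cdot y)\not\subseteq\mathcal N(S\cdot zy)$, or $y^\omega\in\mathcal N(S_0)$ and $(zy)^\omega\notin\mathcal N(S)$.

Given these data, let $z$ be the walk with profile $F$ from item 2. Let $y$ be the concatenation of the walks with profile $E$, one for each vertex of $z$. It has profile $E$, so it is idempotent. The subgraph induced by the vertices of $y$ forms a pattern that contains $z$ and satisfies $S\cdot\Lambda\subseteq S$. Item 3 then gives a failure of (C1) or (C2) for $q=s^{-1}L$.

Conversely, take a failure with $q=s^{-1}L$, and let $S_0$ be the set reached by $s$. Replace $y$ by a power with idempotent profile. This power is congruent to $y$, so the failure persists. Map each vertex $v$ of the pattern to the pair consisting of its label and the union of the sets $S_0\cdot w$, where $w$ ranges over the walks from $x$ to $v$. This map is a label-preserving homomorphism into $\mathcal G$. The images of $x$, $y$ and $z$ satisfy items 1–3, with $S=S_0\cdot\Lambda$.

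The data have polynomial size. Items 1 and 2 are checked by guessing words and walks one step at a time. Item 3 depends only on the profiles, and consists of one inclusion test for Büchi automata [17] and two lasso tests. All of this can be done in polynomial space. ∎

**Lemma 12.** *LTL ↦ CTL is EXPSPACE-hard, even for formulae that define safety languages.*

*Proof.* We use the EXPSPACE-complete corridor tiling problem [8]. Its input consists of a set $T$ of tiles, horizontal and vertical compatibility relations, tiles $t_I$ and $t_F$, and a number $n\ge1$ in unary. It asks for a tiling of width $2^n$ and some finite height that starts with $t_I$ and ends with $t_F$.

Let $\Delta=T\times\{0,\dots,2^n-1\}$ be the set of *cells*, each consisting of a tile and a column. Let $\Sigma=\Delta\cup\{\sharp\}$. A word over $\Delta$ is *framed* if it starts with $(t_I,0)$ and ends with $(t_F,2^n-1)$. It is *faulty* if one of the following holds.

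- It has length two, and either the column is not incremented modulo $2^n$, or the first column is below $2^n-1$ and the tiles are horizontally incompatible.
- Its first and last cells have the same column and vertically incompatible tiles, and exactly one cell other than the first has column $0$.

Tilings, read row by row, are precisely the framed words without a faulty factor.

Call a block of cells between two consecutive occurrences of $\sharp$ a *segment*; it may be empty. Let $L$ consist of the infinite words that have no factor of either of these forms:

- **Type 1:** $\sharp u\sharp$, where $u$ is faulty.
- **Type 2:** $\sharp u\sharp(\Delta\sharp)^*\sharp$, where $u\in\Delta^*$ is not framed and $|u|\ne1$.

Encode letters by valuations of polynomially many propositions, with the columns in binary and all unused valuations read as $\sharp$. This encoding does not affect CTL-definability.

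Then $L$ is defined by an LTL formula of polynomial size. From inside a segment, an until formula can read any bit of its last cell, so the first and last cells can be compared bit by bit. The other requirements involve a constant number of next and until operators.

As a safety language, $L$ is recognised by a DBW. It also satisfies (C2): if $y^\omega\notin q$, then some power of $y$ has no continuation in $q$, and that power belongs to $\Lambda$. By Theorem 1, it remains to show that (C1) fails if and only if a tiling exists.

*From a tiling to a failure.* Let $c_1\dots c_k$ be a tiling. Take a simple cycle spelling $\sharp c_1\sharp c_2\dots\sharp c_k$, and add the edges $c_i\to c_{i+1}$ for $i<k$. Let $x$ be the first vertex and $y$ an idempotent power of the cycle. Put

$$z=\sharp c_1c_2\dots c_k,\qquad s=\sharp,\qquad\gamma=\sharp(\sharp c_1)^\omega.$$

The word $sy\gamma$ has a factor of type 2, with $u$ empty. In a word of $s\Lambda zy\gamma$, every segment is a factor of the tiling, so none is faulty. Such a word has exactly two empty segments. The first has no segment before it. Before the second, the last segment of length other than one is the framed word $c_1\dots c_k$. Hence $s\Lambda zy\gamma\subseteq L$, and (C1) fails.

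*From a failure to a tiling.* Suppose that $s\Lambda zy\gamma\subseteq L$ and $sy\gamma\notin L$. By idempotence, $sy^{10}\gamma\notin L$, while $sy^jzy^{10-j}\gamma\in L$ for $0\le j\le9$. Fix an occurrence of a forbidden factor in $sy^{10}\gamma$. The insertions of $z$ at $j=0$ and at $j=9$ must both destroy it. So the first nine copies of $y$ lie strictly inside it. We now examine the insertion at $j=4$.

Suppose first that $y$ contains no $\sharp$. Every letter of $z$ occurs in $y$, so the insertion only lengthens the segment $u$, without changing its first or last cell. A factor of type 2 therefore survives. For type 1, the word $u$ is faulty of the second kind. Then $y$ has no cell in column $0$, so neither has $z$, and this factor survives too. Both outcomes are impossible.

Thus $y$ contains $\sharp$, and the occurrence has type 2. The second to ninth copies of $y$ lie in its part $\sharp(\Delta\sharp)^*$. So cells and $\sharp$ alternate around the closed walk $y$. Consequently, every cell vertex of the pattern has a predecessor and a successor labelled $\sharp$.

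After the insertion, let $u'$ be the last segment of length other than one before the final empty segment of the occurrence. It exists, since $u$ is a candidate. As the new word is in $L$, the segment $u'$ is framed. It is therefore not $u$, so it was created by the insertion and is a factor of $yzy$.

Every non-empty factor $u''$ of $u'$ is thus spelled by consecutive vertices of a walk in the pattern. That walk can be extended by $\sharp$ at both ends, and then to a closed walk at $x$. So $\sharp u''\sharp$ occurs in a word of $\Lambda$. Since $s\Lambda zy\gamma\subseteq L$, the word $u''$ is not faulty. Hence $u'$ is a tiling. ∎

*Proof of Theorem 2.* Given an LTL formula, construct an exponential-size Büchi automaton for its negation [18] and apply Lemma 11. Recognisability by a DBW can also be tested in exponential space [12]. Theorem 1 then gives the upper bound. The lower bound is Lemma 12. ∎

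*Proof of Corollary 3.* Given an MSO-definable tree language $T$, compute the regular language $L$ of words that label an infinite path from the root of some member of $T$. Uniform trees show that $L$ is the only word language that can satisfy $T=\triangle[L]$. This equality is decidable [16]. If it holds, test item 3 of Theorem 1, using [6] for LTL-definability, [13] for DBW-recognisability, and Lemma 11. ∎

We finally turn to PCTL, where the obstruction involves only three words.

*Proof of Theorem 4.* Hardness is proved in [12], and (F2) transfers both bounds to LTL ↦ PCTL. For the upper bound, let $\varphi$ define $L$ and put $N=|\varphi|+2$. We claim that no DBW recognises $L$ if and only if there are a word $s$ and non-empty words $u,v$ such that

$$s(u^Nv)^Nu^\omega\in L\qquad\text{and}\qquad s(u^Nv)^\omega\notin L. \tag{6}$$

Suppose that no DBW recognises $L$, and take a deterministic Muller automaton for it. By Landweber's theorem [13], some reachable state carries an accepting loop $u$ and a rejecting loop $v$ that visits all states of the first loop. With $s$ leading to that state, (6) holds.

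Conversely, suppose that (6) holds and that a DBW with fewer than $N'$ states recognises $L$, where $N'\ge N$. By (F1), $s(u^{N'}v)^ju^\omega\in L$ for all $j\ge N$. So from the state reached on $s(u^{N'}v)^j$, the run on $u^{N'}$ already visits an accepting state. The automaton therefore accepts $s(u^{N'}v)^\omega$. By (F1), this contradicts (6).

To test (6), annotate each position of the two words with the set of subformulae of $\varphi$ that hold there. An annotation is correct exactly when it agrees with the letters, obeys the Boolean and one-step expansion laws, and fulfils every asserted until formula. On a periodic tail, the correct annotation has the same period. The two prefixes and one period of each tail together consist of $O(N^2)$ occurrences of $s$, $u$ and $v$.

Guess the annotations at the boundaries of these occurrences. Then guess each of $s$, $u$ and $v$ letter by letter, annotating all its occurrences in parallel. Check the local laws, the boundary annotations, and the required truth values of $\varphi$. Check also that every until formula asserted in a period is fulfilled somewhere in that period. Only polynomially many annotations are stored at any time, so Savitch's theorem gives membership in PSPACE. ∎

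## 7 Conclusions

We have characterised the regular languages $L$ for which $\triangle[L]$ is definable in CTL (Theorem 1). It follows that LTL ↦ CTL is EXPSPACE-complete (Theorem 2), whereas LTL ↦ PCTL is PSPACE-complete (Theorem 4). Together with the result of Clarke and Draghicescu, this decides the common fragment of CTL and LTL in both directions.

Our argument relies on the fact that membership in $\triangle[L]$ is refuted by a single path. It does not decide PCTL ↦ CTL or CTL\* ↦ CTL for arbitrary inputs. Nor does it address the conjecture of [2] that PCTL is the common fragment of CTL\* and the alternation-free μ-calculus.
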